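\documentclass[11pt,letterpaper]{amsart}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hm}{\mathcal{H}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\title[Stationary varifolds with real multiplicities]{Singular sets of weighted geodesic nets and of stationary varifolds with real multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

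\begin{abstract}
We prove that a stationary varifold with density at least $1$ need not be regular almost everywhere. There is such a $2$-varifold in a cube in $\R^3$ whose singular set has positive area and carries almost all of the mass. Examples exist in every dimension $m\geq 2$ and every codimension. This settles, in the negative, the problem of almost everywhere regularity under the hypotheses of Allard's theorem. In $\R^4$ we obtain a complete example with density between $1$ and $2$, and we show that $2$ is optimal.

In dimension one we prove that the singular set is always countable. This strengthens the theorem of Allard and Almgren that it has length zero.
\end{abstract}

\maketitle

\section{Introduction}

A stationary geodesic net is a graph made of geodesics with positive integer multiplicities whose tensions cancel at each vertex. W.~Allard and F.~Almgren [AA] proved that every stationary integral $1$-varifold is locally such a net. Recently I.~Frolov, D.~Gorodkov, D.~Korshunov and A.~Nabutovsky [FGKN] made this quantitative: they bounded the number of vertices of a closed net on a surface in terms of its length. H.~Bosch [Bo] bounded the number of vertices of nets in $\R^n$ that are close to a multiple of a line. These results belong to the one-dimensional case of a basic question: how large can the singular set of a stationary varifold be? We study this question in the generality in which the regularity theory was founded in [A] and [AA]. There the multiplicities are real numbers bounded away from zero.

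\begin{definition}
An \emph{$m$-varifold} $V$ in a Riemannian manifold is a Radon measure on the bundle of tangent $m$-planes $T$. Its projection to the manifold is denoted by $\mu$, and $\spt V$ is the support of $\mu$. The varifold is \emph{stationary} if its first variation
$$\delta V(Y)=\int \dv_T Y\,dV$$
vanishes for all compactly supported smooth vector fields $Y$.
\end{definition}

Let $\omega_m$ be the volume of the unit $m$-ball. For a stationary varifold the monotonicity formula shows that the \emph{density} $\Theta(p)=\lim_{r\to0}\mu(B_r(p))/(\omega_mr^m)$ exists everywhere and is upper semicontinuous.

\begin{definition}
A stationary varifold has \emph{density at least one} if $\Theta\geq1$ holds $\mu$-almost everywhere, and hence everywhere on $\spt V$. It is \emph{integral} if, in addition, $\Theta$ is an integer almost everywhere. A point of $\spt V$ is \emph{regular} if near this point $\spt V$ is an embedded $m$-dimensional $C^1$ submanifold. The remaining points of $\spt V$ form the \emph{singular set} $\Sing V$.
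\end{definition}

Allard [A] proved that a stationary varifold with density at least one is rectifiable and that its regular points are dense in its support. His theorem leaves the following question open.

\medskip\noindent
{\bf Problem.} Let $V$ be a stationary $m$-varifold with density at least one. Is $\mu(\Sing V)=0$?
\medskip

The answer is positive for $m=1$ [AA]. It is negative without the lower bound on the density, as one sees from countably many parallel planes with summable weights. It is also negative if stationarity is replaced by bounded mean curvature ([A, 8.1], [Br, 6.1]). For stationary \emph{integral} varifolds, J.~Hirsch and L.~Spolaor [HS] treated two-valued Lipschitz graphs. Two recent preprints [O1], [O2] resolve the integral case in Euclidean space: the singular set has measure zero, and even has dimension at most $m-1$. We do not use these results. To the best of our knowledge, the Problem was open for all $m\geq2$.

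Our first result shows that the answer is negative. A bounded component of the complement of a closed set $K\subset\R$ will be called a \emph{gap} of $K$.

\begin{theorem}\label{t1}
Let $K\subset[-1,1]$ be a closed nowhere dense set that contains $\pm1$, and let $0<\varepsilon<1$. Put $Q=(-1,1)^3$ and $Z=(K\times\R\times\{0\})\cap Q$. There is a stationary $2$-varifold $V$ of finite mass in $Q$ with the following properties.

(1) $V$ is the sum of $Z$, taken with multiplicity $4$, and of four real-analytic minimal graphs over $I\times(-1,1)$ for each gap $I$ of $K$. These graphs have gradients at most $\varepsilon$ and constant multiplicities in $(1,1+\varepsilon)$.

(2) Every point of $Z$ is singular.

In particular, if $K$ has positive length, then $V$ has density at least one and $\Sing V$ has positive area.
\end{theorem}

\begin{corollary}\label{c1}
For all $2\leq m<n$ and $\varepsilon>0$ there is a nonzero stationary $m$-varifold of finite mass in $(-1,1)^n$ such that $1\leq\Theta\leq4$ almost everywhere and the regular points carry less than the fraction $\varepsilon$ of the mass.
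\end{corollary}

In codimension two we need only two sheets, and the example can be defined in the whole space.

\begin{theorem}\label{t2}
Let $K\subset\R$ be a closed nowhere dense set that is unbounded above and below. There is a stationary $2$-varifold in $\R^4$ with $1\leq\Theta\leq2$ almost everywhere whose singular set contains $K\times\R\times\{0\}\subset\R\times\R\times\R^2$.
\end{theorem}

The number $2$ cannot be lowered.

\begin{theorem}\label{t3}
Let $V$ be a stationary $m$-varifold with density at least one in an open subset of $\R^n$. If a tangent cone of $V$ at $p$ is a plane with multiplicity less than $2$, then $p$ is regular. Consequently, $\mu(\Sing V\cap\{\Theta<2\})=0$.
\end{theorem}

Finally, we return to $m=1$. Call a point of $\spt V$ a \emph{vertex} if $V$ is not a constant multiple of a geodesic arc in any neighborhood of this point. The vertices form a closed set that contains $\Sing V$. With real multiplicities vertices can accumulate (see section 6.3), so there is no bound like the one in [FGKN]. We prove that they can accumulate only in a very restricted way. Recall that the derived set of a closed set is the set of its accumulation points.

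\begin{theorem}\label{t4}
Let $V$ be a stationary $1$-varifold with density at least one in a smooth Riemannian manifold, and let $\Sigma$ be its set of vertices. At each accumulation point $x$ of $\Sigma$,
$$\limsup_{y\to x,\ y\in\Sigma\setminus\{x\}}\Theta(y)\leq\Theta(x)-1 .$$
Consequently, the $k$th derived set of $\Sigma$ is contained in $\{\Theta\geq k+1\}$, and $\Sigma$ is countable.
\end{theorem}

\noindent
{\bf Remarks.} 1. The multiplicities of the graphs in Theorem \ref{t1} can be taken from any prescribed subset of $(1,\infty)$ with infimum $1$, for example from $\{1+1/k: k\in\mathbb N\}$. Thus the theorem of [O1] fails for rational multiplicities, even if all of them are very close to positive integers.

\noindent
2. At almost every point of $Z$ the varifold has a tangent plane, so these are flat singular points. Every sheet is a minimal graph of codimension one, and is therefore stable.

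\noindent
3. We do not know whether there is a compactly supported example in a closed manifold. We also do not know the optimal replacement for the number $4$ in codimension one; by Theorems \ref{t1} and \ref{t3} it lies between $2$ and $4$.

\section{Main ideas and plan of the paper}

\subsection{Splitting a plane along thin strips}
We start from a plane of multiplicity $4$. For each gap $I$ we remove the strip $I\times(-1,1)$ and insert four minimal sheets of a common multiplicity $\theta$ that are attached to the two long sides of the strip. The use of a Cantor set of positive measure follows the examples with bounded mean curvature in [A] and [Br]. The new difficulty is to make the insertion exactly stationary.

Suppose that the sheets leave a side of the strip at angles $\alpha_i(y)$, where $y$ is the coordinate along the side. They pull in the same way as the removed strip if and only if
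$$\sum_i\sin\alpha_i(y)=0,\qquad \theta\sum_i\cos\alpha_i(y)=4\qquad\text{for all }y.$$
The second condition seems to be incompatible with the shape of the strip. A minimal graph that vanishes on both sides of a thin strip must grow at least exponentially along it, and one expects its boundary slopes to grow as well. For two symmetric sheets in $\R^3$ the condition forces a constant angle, and then the sheets are planar and cannot return to the other side.

With four sheets the angles can vary. We take
$$\sin\frac{\alpha_i}{2}=\pm b\cos\psi(y),\ \ \pm b\sin\psi(y),$$
so that $\sum_i\cos\alpha_i=4(1-b^2)$ for any function $\psi$. We then solve the classical Bj\"orling problem with these boundary data. For $\psi=\pi/4+\lambda\cosh y$ the solution is periodic across the strip, and one number $\lambda$ can be adjusted to bring the sheets back to the plane. The sheets do grow, even doubly exponentially, but only in the interior of the strip.

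This growth does no harm, because $b$ can be as small as we like, separately for each gap. Here we use real multiplicities: $\theta=1/(1-b^2)$. With integer multiplicities the deficit $\sum_i\theta(1-\cos\alpha_i)$ would be an integer, and $b$ could not be small.

\subsection{Small density and dimension one}
When the density is less than $2$ there is room for only one sheet. We prove Theorem \ref{t3} by Allard's method of excess decay. The only addition is an argument that does not require the multiplicity to be nearly constant in advance.

For a $1$-varifold we look along one ray of the tangent cone at $x$. The total tension through a cross-section is nearly $\Theta(x)$ at most, and every point of the cross-section uses up nearly one unit of it. So a vertex whose density exceeds $\Theta(x)-1$ by a definite amount is alone in its cross-section. Between two such vertices the varifold has to be a single geodesic.

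\subsection{Plan of the rest of the paper}
In section 3 we construct the minimal strips. In section 4 we insert them into a plane and prove Theorems \ref{t1} and \ref{t2} and Corollary \ref{c1}. These two sections are independent of the rest. Section 5 contains the proof of Theorem \ref{t3}, and section 6 the proof of Theorem \ref{t4}.

\section{Minimal strips with prescribed boundary tension}

We write points of $\R^{2+k}$ as $(x,y,z)$ with $z\in\R^k$, and $e_1$ is the unit vector along the $x$-axis. We use the Weierstrass representation (cf.\ [Os]). Let $\Phi$ be a nowhere vanishing holomorphic $\C^n$-valued function of $\zeta=s+it$ on a convex domain containing $0$, with $\sum_j\Phi_j^2=0$. Then
\begin{equation}\label{W}
X(\zeta)=\Re\int_0^\zeta\Phi\,d\zeta
\end{equation}
is a conformal minimal immersion, with $X_s=\Re\Phi$ and $X_t=-\Im\Phi$.

We also use the Bessel function $J_0(\lambda)=\frac1\pi\int_0^\pi\cos(\lambda\cos s)\,ds$. It satisfies $J_0(2)>0>J_0(3)$. Note that $\int_0^\pi\sin(\lambda\cos s)\,ds=0$.

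\subsection{Four strips in $\R^3$}

\begin{lemma}\label{l1}
Let $I$ be a bounded open interval, and let $\varepsilon>0$. For every $\theta>1$ that is sufficiently close to $1$ there are real-analytic functions $f_1,\dots,f_4$ on $\bar I\times[-1,1]$ with minimal graphs such that:

(a) $f_i=0$ on $\partial I\times[-1,1]$, and $|\nabla f_i|\leq\varepsilon$ everywhere;

(b) at each point of $\partial I\times[-1,1]$ the sum of the inward unit conormals of the four graphs is $4/\theta$ times the inward unit conormal of the flat strip;

(c) at all but finitely many of these points the four conormals are distinct.
\end{lemma}

\begin{proof}
Define $b\in(0,1)$ by $\theta=1/(1-b^2)$. Put $T=\pi/|I|$ and $R=\{s+it:0\leq s\leq\pi,\ |t|\leq T\}$. For $\lambda\in[2,3]$ let
$$\phi(\zeta)=\frac\pi4+\lambda\cos\zeta,\qquad q=b\cos\phi,\qquad c=1-2q^2,\qquad d=2q\sqrt{1-q^2}.$$
On $R$ we have $|q|\leq b\,e^{3\sinh T}$. So for small $b$ the functions $c$ and $d$ are holomorphic near $R$, with the principal branch of the root. As $b\to0$, they tend to $1$ and $0$ uniformly in $\zeta\in R$ and $\lambda\in[2,3]$. Since $c^2+d^2=1$, we can apply \eqref{W} to $\Phi=(c,-i,d)$. We obtain a minimal immersion $X$ of $R$ whose second coordinate is $y=t$.

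First we choose $\lambda$. As $b\to0$,
$$\frac1b\int_0^\pi d(s)\,ds\longrightarrow2\int_0^\pi\cos\Big(\frac\pi4+\lambda\cos s\Big)ds=\sqrt2\,\pi J_0(\lambda).$$
The integral on the left is real and continuous in $\lambda$. For small $b$ it is positive at $\lambda=2$ and negative at $\lambda=3$. We fix $\lambda\in(2,3)$ at which it vanishes.

The substitution $s\mapsto\pi-s$ interchanges $\cos\phi$ and $\sin\phi$. Hence $\int_0^\pi\cos^2\phi\,ds=\pi/2$, and $\int_0^\pi c(s)\,ds=\pi(1-b^2)$. Denote this number by $w$. We have shown that $X(0)=0$ and $X(\pi)=(w,0,0)$.

Next we examine the sides $s=0$ and $s=\pi$. There $\cos\zeta=\pm\cosh t$. So with $\psi(t)=\pi/4+\lambda\cosh t$ we have
\begin{equation}\label{q}
q(it)=b\cos\psi(t),\qquad q(\pi+it)=b\sin\psi(t).
\end{equation}
In particular $c$ and $d$ are real on both sides, and there $X_t=(0,1,0)$ and $X_s=(c,0,d)$. Therefore
$$X(it)=(0,t,0),\qquad X(\pi+it)=(w,t,0).$$
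The inward unit conormal is $(c,0,d)$ on the first side and $-(c,0,d)$ on the second.

For small $b$ we have $\partial x/\partial s=\Re c>0$. Thus $X(R)$ is the graph of a real-analytic function $f$ on $[0,w]\times[-T,T]$ that vanishes for $x=0$ and for $x=w$. Since $X_s\to(1,0,0)$ and $X_t\to(0,1,0)$ uniformly as $b\to0$, we have $|\nabla f|\leq\varepsilon$ for small $b$.

Consider the four functions $\pm f(x,y)$ and $\pm f(w-x,y)$. At the point $(0,t,0)$ the inward conormals of their graphs are
$$\big(c(it),\,0,\,\pm d(it)\big),\qquad\big(c(\pi+it),\,0,\,\mp d(\pi+it)\big).$$
By \eqref{q} their sum is
$$2\big(2-2b^2\cos^2\psi-2b^2\sin^2\psi\big)e_1=4(1-b^2)e_1=\frac4\theta\,e_1 .$$
They are distinct whenever the four numbers $\pm\cos\psi$, $\pm\sin\psi$ are distinct, that is, whenever $\psi(t)\notin\frac\pi4\mathbb Z$. This excludes finitely many $t\in[-T,T]$. The union of the four graphs is symmetric under $x\mapsto w-x$, so the corresponding statements hold on the side $x=w$.

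Finally, dilate by the factor $|I|/w$ and translate. The graphs are now defined over $\bar I\times[-\theta,\theta]$, and we restrict them to $\bar I\times[-1,1]$.
\end{proof}

\subsection{Two strips in $\R^4$}

\begin{lemma}\label{l2}
Let $I$ be a bounded open interval, and let $L>0$. For every $\theta>1$ that is sufficiently close to $1$ there is a real-analytic map $f:\bar I\times\R\to\R^2$ with minimal graph such that:

(a) $f=0$ on $\partial I\times\R$, and $|\nabla f|\leq1$ on $\bar I\times[-L,L]$;

(b) at each point of $\partial I\times\R$ the inward unit conormals of the graphs of $f$ and $-f$ are distinct, and their sum is $2/\theta$ times the inward unit conormal of the flat strip.
\end{lemma}

\begin{proof}
Define $a\in(0,\pi/2)$ by $\theta=1/\cos a$. Let $\lambda$ be a zero of $J_0$, and put
$$g(\zeta)=\big(\cos(\lambda\cos\zeta),\ \sin(\lambda\cos\zeta)\big),\qquad U(s,t)=\Re\int_0^{s+it}g\,d\zeta .$$
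Since $g_1^2+g_2^2=1$, we can apply \eqref{W} to $\Phi=(\cos a,-i,g\sin a)$. We obtain the minimal surface
$$X(s,t)=\big(s\cos a,\ t,\ U(s,t)\sin a\big),\qquad0\leq s\leq\pi,\quad t\in\R .$$
We have $U(0,0)=0$ and $U(\pi,0)=(\pi J_0(\lambda),0)=0$. On the lines $s=0$ and $s=\pi$ the vector $g$ is real and has length $1$. So $U_t=0$ on these lines, and $U$ vanishes on both of them.

The inward unit conormal is $(\cos a,0,g\sin a)$ on the first line and $-(\cos a,0,g\sin a)$ on the second. Adding the conormal of the surface reflected by $z\mapsto-z$, we obtain $\pm2\cos a\,e_1$. Now dilate by the factor $|I|/(\pi\cos a)$ and translate. This gives (b). As $U$ does not depend on $a$, the gradient of the resulting map $f$ tends to $0$ uniformly on $\bar I\times[-L,L]$ when $a\to0$. This gives (a).
\end{proof}

\section{Proofs of Theorems \ref{t1} and \ref{t2}}

For a rectifiable set $S$ let $|S|$ denote the associated varifold of multiplicity one. If $S$ is a minimal surface that is smooth up to its boundary and $\nu$ is its inward unit conormal, then
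\begin{equation}\label{fv}
\delta|S|(Y)=-\int_{\partial S}\langle Y,\nu\rangle .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $I_1,I_2,\dots$ be the gaps of $K$, and put $S_j=I_j\times(-1,1)\times\{0\}$. For each $j$ choose $\theta_j\in(1,1+\varepsilon)$ so close to $1$ that Lemma \ref{l1} applies to $I_j$. Let $W_j$ be the sum of the four graphs over $I_j\times(-1,1)$, each with multiplicity $\theta_j$. By (a) these graphs lie in $Q$. Define
$$V=4|Z|+\sum_jW_j .$$
The mass of $W_j$ is at most $4(1+\varepsilon)^2\Hm^2(S_j)$. Therefore $V$ is a rectifiable varifold of finite mass.

Let $Y$ be a smooth vector field with compact support in $Q$. It vanishes near $y=\pm1$. So \eqref{fv} and part (b) of Lemma \ref{l1} give $\delta W_j(Y)=4\,\delta|S_j|(Y)$. The sets $Z,S_1,S_2,\dots$ form a partition of the square $P=Q\cap\{z=0\}$. All the series involved converge absolutely, since the masses are summable. Hence
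$$\delta V(Y)=4\,\delta|Z|(Y)+\sum_j4\,\delta|S_j|(Y)=4\,\delta|P|(Y)=0 .$$
Thus $V$ is stationary.

The density of a rectifiable varifold equals its multiplicity almost everywhere. The four functions over $I_j$ are analytic and, by (c), distinct. So their graphs meet in a set of area zero. Hence $\Theta=4$ almost everywhere on $Z$, and $\Theta=\theta_j$ almost everywhere on the graphs over $I_j$.

It remains to prove (2). Let $x_0\in(-1,1)$ be an endpoint of a gap. By (c), for all but finitely many $y$ the support of $V$ contains several smooth sheets that leave the point $(x_0,y,0)$ with distinct conormals. These conormals point to the same side of the plane $x=x_0$, so no two of them are opposite. Thus the sheets have different tangent planes, and the point is singular. The set $K$ is nowhere dense, so every point of $K\cap(-1,1)$ is an endpoint of a gap or a limit of such endpoints. The singular set is closed in $Q$, and therefore it contains $Z$.
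\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $K$ have length $2-\tau$. In Theorem \ref{t1} the mass of $Z$ is $8(2-\tau)$, and the mass of all the graphs is at most $32\tau$. A small $\tau$ proves the case $m=2$, $n=3$. In general, take the product of this varifold with $(-1,1)^{m-2}$ and include $(-1,1)^{m+1}$ in $(-1,1)^n$. The product is stationary and has the same multiplicities. Its sheets still meet with different tangent planes along the junctions, so all points of $Z\times(-1,1)^{m-2}$ are singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
All components $I_1,I_2,\dots$ of $\R\setminus K$ are bounded. Apply Lemma \ref{l2} to $I_j$ with $L=j$ and with some $\theta_j<2$. Let $W_j$ be the sum of the graphs of $f$ and $-f$ over $I_j\times\R$, each with multiplicity $\theta_j$. Put
$$V=2\,|K\times\R\times\{0\}|+\sum_jW_j .$$
Consider the part of $V$ over the square $[-k,k]^2$. The graphs with $j\geq k$ have gradient at most $1$ there, so their total mass is finite. Each of the finitely many other graphs has finite mass there as well. Thus $V$ has locally finite mass. The rest of the proof of Theorem \ref{t1} applies, with $2$ in place of $4$ and with Lemma \ref{l2} in place of Lemma \ref{l1}.
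\end{proof}

\section{Points of density less than two}

We identify an $m$-plane with the orthogonal projection onto it, and put
$$E(p,r,P)=r^{-m}\int_{B_r(p)}|T-P|^2\,dV .$$
Fix $\alpha\in(0,1)$. In this section $V$ is stationary with density at least one, and constants depend only on $m$, $n$ and $\alpha$. We use the following three facts from Allard's theory. None of them requires integer multiplicities.

\smallskip\noindent
(A) \emph{The regularity theorem} ([A, \S8], [S, \S24]). There is $\varepsilon_0>0$ such that $p\in\spt V$ is regular whenever $\Theta(p)<1+\varepsilon_0$.

\smallskip\noindent
(B) \emph{The tilt estimate} ([S, \S22]). If $A$ is an affine plane parallel to $P$, then
$$E(p,r,P)\leq Cr^{-m-2}\int_{B_{2r}(p)}\dist(\cdot,A)^2\,d\mu .$$

\noindent
(C) \emph{Lipschitz approximation} ([S, \S20]). There are $\gamma\in(0,1/4)$, $\beta\in(0,1/2)$ and $C$ with the following property. Suppose that $0\in\spt V$ and $\mu(B_1(0))\leq(2-\alpha)\omega_m$. Let $E=E(0,1,P)$, and write points as $(x,z)\in P\times P^\perp$. Then there is a $1$-Lipschitz map $f:P\cap B_\gamma(0)\to P^\perp$ with $|f|\leq CE^\beta$ such that, inside $B_\gamma(0)$, the symmetric difference of $\spt V$ and the graph of $f$ has $\Hm^m$-measure at most $CE$.

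\smallskip
In (C), the monotonicity formula gives $\Theta\leq C$ on $B_{1/2}(0)$. So the symmetric difference also has $\mu$-measure at most $CE$. A ball of radius $s$ centered on $\spt V$ has mass at least $\omega_ms^m$. After decreasing $\gamma$ and $\beta$ we therefore also have
\begin{equation}\label{height}
|z|\leq CE^\beta\quad\text{on }\spt V\cap B_\gamma(0).
\end{equation}

\begin{lemma}\label{l3}
There are $\kappa\in(0,1/2)$ and $\varepsilon_1>0$ with the following property. If $0\in\spt V$, $\mu(B_1(0))\leq(2-\alpha)\omega_m$ and $E(0,1,P)\leq\varepsilon_1$, then $E(0,\kappa,P')\leq\kappa E(0,1,P)$ for some plane $P'$.
\end{lemma}

\begin{proof}
The number $\kappa\leq\gamma/8$ will be fixed at the end. If there is no suitable $\varepsilon_1$, then there is a sequence of counterexamples $V_k$ with the same $P$ and with $0<E_k=E(0,1,P)\to0$. Pass to a convergent subsequence. By \eqref{height} and the constancy theorem, the limit in $B_\gamma(0)$ is $\theta|P|$ for a constant $\theta\geq1$.

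Let $f_k$ be the maps given by (C), and let $D=P\cap B_{\gamma/2}(0)$. Restrict $\mu_k$ to the graph of $f_k|_D$ and project it to $D$. We obtain a measure $g_k\,dx$ with $0\leq g_k\leq C$ and $g_k\to\theta$ weakly.

Almost everywhere on the intersection of the graph with $\spt V_k$ their tangent planes agree, and there $|\nabla f_k|\leq C|T-P|$. The rest of the graph has measure at most $CE_k$. Hence $\int_D|\nabla f_k|^2\leq CE_k$. Let $c_k$ be the mean of $f_k$ over $D$; note that $c_k\to0$. After passing to a subsequence, $u_k=(f_k-c_k)/\sqrt{E_k}$ converges strongly in $L^2(D)$ to a map $u$ with $\|u\|_{L^2}\leq C$.

We claim that $u$ is harmonic. Take $\varphi\in C_c^\infty(D)$ and a unit vector $e\in P^\perp$. For large $k$, \eqref{height} allows us to use in $B_\gamma(0)$ the vector field
$$Y=\varphi(x)\,e-\langle z-c_k,e\rangle\,\nabla\varphi(x).$$
The two terms with first derivatives of $\varphi$ in $\dv_TY$ cancel, and we obtain
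$$\int_{B_\gamma(0)}\langle z-c_k,e\rangle\,\tr(T\,D^2\varphi)\,dV_k=0 .$$
Since $|P(T-P)P|\leq C|T-P|^2$, replacing $\tr(T\,D^2\varphi)$ by $\Delta\varphi$ causes an error $O(E_k)$. Discarding the part of $V_k$ off the graph causes an error $O(E_k)$ as well. Therefore
$$\int_Dg_k\,\langle u_k,e\rangle\,\Delta\varphi\,dx=O(\sqrt{E_k}).$$
As $u_k$ converges strongly and $g_k$ weakly, $\int_D\langle u,e\rangle\Delta\varphi=0$. This proves the claim.

Let $\ell$ be the first order Taylor polynomial of $u$ at $0$. Then $|u-\ell|\leq C\kappa^2$ on $P\cap B_{2\kappa}(0)$. Let $A_k$ be the graph of $c_k+\sqrt{E_k}\,\ell$. The part of $\mu_k$ off the graph of $f_k$ has mass $O(E_k)$, and by \eqref{height} it lies at distance $o(1)$ from $A_k$. Hence
$$\limsup_{k\to\infty}\frac1{E_k}\int_{B_{2\kappa}(0)}\dist(\cdot,A_k)^2\,d\mu_k\leq C\kappa^{m+4}.$$
By (B), for large $k$ the plane $P_k'$ parallel to $A_k$ satisfies $E(0,\kappa,P_k')\leq C\kappa^2E_k$. Here $C$ does not depend on $\kappa$ or on the sequence. Choosing $\kappa<1/C$, we reach a contradiction.
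\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\theta|P|$ be a tangent cone at $p$, and choose $\alpha$ with $\theta<2-\alpha$. Let $0<\eta<\varepsilon_1$. After a dilation, all points $p'\in\spt V$ in some neighborhood of $p$ satisfy
$$\mu(B_1(p'))\leq(2-\alpha)\omega_m,\qquad\mu(B_\gamma(p'))\geq(\theta-\eta)\omega_m\gamma^m,\qquad E(p',1,P)\leq\eta .$$
Fix such a point $p'$. By monotonicity, the bound $2-\alpha$ on the mass ratio persists at all smaller scales. So we can iterate Lemma \ref{l3} and obtain planes $P_i$ with $E(p',\kappa^i,P_i)\leq\kappa^i\eta$.

The monotonicity identity reads
$$\frac{\mu(B_\gamma(p'))}{\omega_m\gamma^m}-\Theta(p')=\frac1{\omega_m}\int_{B_\gamma(p')}\frac{|T^\perp(\xi-p')|^2}{|\xi-p'|^{m+2}}\,dV(\xi,T).$$
On the part of the support where $\gamma\kappa^{i+1}\leq|\xi-p'|<\gamma\kappa^i$, the rescaled estimate \eqref{height} gives
$$|T^\perp(\xi-p')|\leq\kappa^i|T-P_i|+C\kappa^i(\kappa^i\eta)^\beta .$$
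So the integral is at most $C\sum_i\big(\kappa^i\eta+(\kappa^i\eta)^{2\beta}\big)\leq C\eta^{2\beta}$.

We conclude that $\Theta\geq\theta'=\theta-\eta-C\eta^{2\beta}$ on $\spt V$ near $p$. For small $\eta$ the varifold $V/\theta'$ has density at least one near $p$, and its density at $p$ is less than $1+\varepsilon_0$. By (A), $p$ is regular. The last assertion of the theorem follows because $V$ is rectifiable, so that at almost every point it has a tangent plane with multiplicity $\Theta$.
\end{proof}

\section{Weighted geodesic nets}

In this section $V$ is a stationary $1$-varifold with density at least one in a Riemannian manifold of dimension $n$. We denote by $v$ a unit vector spanning the tangent line $T$; all our integrands are even in $v$.

We use the following result of [AA]. At each $y\in\spt V$ the tangent cone is unique. It is a finite sum of rays with unit directions $v_k$ and multiplicities $\theta_k\geq1$, and
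$$\sum_k\theta_kv_k=0,\qquad\sum_k\theta_k=2\Theta(y).$$
Because of the lower bound on the density, the rescaled supports converge to the support of this cone locally in the Hausdorff distance. For a function $f$ that is smooth near $y$ put
$$\sigma_f(y)=\sum_k\theta_k\max\{df(v_k),0\}=\frac12\sum_k\theta_k|df(v_k)| .$$

\subsection{Two lemmata}

\begin{lemma}\label{l4}
Let $f$ and $\eta\geq0$ be smooth functions, where $\eta$ has compact support. For each $t$ and each finite set $F\subset\spt V\cap\{f=t\}$,
$$\sum_{y\in F}\eta(y)\sigma_f(y)\leq\int_{\{f\geq t\}}\big|d\eta(v)\,df(v)+\eta\,\nabla^2f(v,v)\big|\,dV .$$
\end{lemma}

\begin{proof}
Let $\chi$ be a smooth nondecreasing function that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Stationarity with respect to $\chi\big(\frac{f-t}h\big)\,\eta\,\nabla f$ shows that
$$\frac1h\int\chi'\Big(\frac{f-t}h\Big)\,\eta\,df(v)^2\,dV$$
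does not exceed the right-hand side of the lemma. The integrand is nonnegative. Fix $R>0$. For small $h$ the balls $B_{Rh}(y)$, $y\in F$, are disjoint. As $h\to0$, the contribution of $B_{Rh}(y)$ tends to the corresponding integral over the tangent cone, which is
$$\eta(y)\sum_k\theta_k\int_0^R\chi'\big(s\,df(v_k)\big)\,df(v_k)^2\,ds=\eta(y)\sum_k\theta_k\,df(v_k)\,\chi\big(R\,df(v_k)\big).$$
Now let $R\to\infty$.
\end{proof}

Call a metric ball $B$ \emph{small} if it has the following two properties. First, for each $p\in B$ the function $\rho_p=\dist(p,\cdot)$ is smooth on $B\setminus\{p\}$, and its Hessian is positive definite on the orthogonal complement of $\nabla\rho_p$. Second, for distinct $p,q\in B$, the points of $B\setminus\{p,q\}$ where $\nabla\rho_p=\pm\nabla\rho_q$ lie on one embedded geodesic arc through $p$ and $q$. Every point is the center of a small ball.

\begin{lemma}\label{l5}
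Let $p,q\in\spt V$ be distinct points of a small ball $B$. Let $G$ be an open and closed subset of $\spt V\setminus\{p,q\}$ whose closure is a compact subset of $B$. Then $G$ contains no vertices.
\end{lemma}

\begin{proof}
The restriction $W$ of $V$ to $G$ is stationary away from $p$ and $q$. Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Use the vector field $\chi(\rho_p/h)\,\chi(\rho_q/h)\,\nabla(\rho_p+\rho_q)$. For small $h$ we obtain
$$\int\chi(\rho_p/h)\,\chi(\rho_q/h)\,\nabla^2(\rho_p+\rho_q)(v,v)\,dW=-J_p-J_q,$$
where
$$J_p=\frac1h\int\chi'(\rho_p/h)\,d\rho_p(v)\big(d\rho_p(v)+d\rho_q(v)\big)\,dW,$$
and $J_q$ is defined symmetrically. If $|a|,|b|\leq1$, then $a(a+b)\geq-(1-|a|)$. Therefore
$$-J_p\leq\frac1h\int\chi'(\rho_p/h)\big(1-|d\rho_p(v)|\big)\,dV .$$
The right-hand side tends to $0$ with $h$, because the tangent cone of $V$ at $p$ consists of rays. The same holds for $q$.

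Both Hessians are nonnegative, so both vanish on $(v,v)$ for $W$-almost every $v$. This means that $v=\pm\nabla\rho_p=\pm\nabla\rho_q$ almost everywhere. Hence $G$ lies on an embedded geodesic arc. By the constancy theorem, near each point of $G$ the varifold is a constant multiple of this arc.
\end{proof}

\subsection{Proof of Theorem \ref{t4}}
Suppose that the inequality fails at $x$. Then there are $c<1$ and vertices $y_j\to x$, $y_j\neq x$, with $\Theta(y_j)\geq\Theta(x)-c$. Let $r=\dist(x,\cdot)$ and $r_j=r(y_j)$, and use normal coordinates centered at $x$.

The tangent cone at $x$ is unique. So in a sufficiently small punctured ball about $x$ the support of $V$ lies in disjoint narrow closed cones around the rays of the tangent cone. After passing to a subsequence, $r_j$ is strictly decreasing and all $y_j$ lie in the cone around one ray, with direction $v_1$ and multiplicity $\theta_1$. The balancing condition gives $\theta_1\leq\sum_{k\neq1}\theta_k$, and so $\theta_1\leq\Theta(x)$. Let $\Gamma$ be the part of $\spt V$ in this cone and in the punctured ball. The restriction of $V$ to $\Gamma$ is stationary in the punctured ball.

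We claim that for large $j$ the point $y_j$ is the only point of $\Gamma\cap\{r=r_j\}$. Rescale distances by the factor $1/r_j$. On the annulus $\{1/4<r<3\}$ the rescaled metrics converge smoothly to the Euclidean one. The rescaled restrictions of $V$ to $\Gamma$ converge to the ray through $v_1$ with multiplicity $\theta_1$. Below $o(1)$ denotes quantities that tend to $0$ as $j\to\infty$, uniformly in the points considered.

Let $\eta=\eta(r)\geq0$ be supported in $(1/2,2)$ and nonincreasing on $[1,2]$, with $\eta(1)=1$. Let $z_1,\dots,z_{n-1}$ be linear coordinates that vanish on $v_1$ and form an orthonormal system. For $f=z_i$ the integrand in Lemma \ref{l4} vanishes on the limiting ray. Hence
$$\sigma_{z_i}(y)=o(1)\qquad\text{for all }y\in\Gamma\cap\{r=1\}.$$
For $f=r$ and $t=1$ the right-hand side of Lemma \ref{l4} tends to $\theta_1\int_1^2|\eta'|=\theta_1$. So any two distinct points $y,y'\in\Gamma\cap\{r=1\}$ satisfy
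$$\sigma_r(y)+\sigma_r(y')\leq\theta_1+o(1).$$
These points converge to $v_1$. Therefore every unit vector $u$ at one of them satisfies
$$1\leq(1+o(1))\Big(|dr(u)|+\sum_i|dz_i(u)|\Big).$$
Summing over the rays of the tangent cone at $y$, we get $\Theta(y)\leq(1+o(1))\big(\sigma_r(y)+\sum_i\sigma_{z_i}(y)\big)$, and the same for $y'$. Thus
$$\Theta(y)+\Theta(y')\leq\theta_1+o(1)\leq\Theta(x)+o(1).$$
If $y=y_j$, then the left-hand side is at least $\Theta(x)-c+1$. This is impossible for large $j$, and the claim follows.

Now fix a large $j$, and put $G=\Gamma\cap\{r_{j+2}<r<r_j\}$. By the claim, $G$ is open and closed in $\spt V\setminus\{y_j,y_{j+2}\}$. Its closure is a compact subset of a small ball about $x$. By Lemma \ref{l5} it contains no vertices. But it contains $y_{j+1}$. This contradiction proves the inequality.

Let $\Sigma^{(k)}$ be the $k$th derived set of $\Sigma=\Sigma^{(0)}$. We have $\Theta\geq1$ on $\Sigma$. By induction, the inequality gives $\Theta\geq k+1$ on $\Sigma^{(k)}$. Since $\Theta$ is finite, $\Sigma$ is the union of the sets $\Sigma^{(k)}\setminus\Sigma^{(k+1)}$. Each of these sets is discrete, and hence countable. \qed

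\subsection{An example with infinitely many vertices}
Examples of this kind go back to [AA]. Here is a short one, based on the inelastic collapse of three particles (cf.\ [MY]).

In the half-plane $\{(t,x):t>0\}$ consider the graphs of three piecewise linear functions $x_1\leq x_2\leq x_3$. Give a segment of slope $k$ the multiplicity $\sqrt{1+k^2}$, so that its tension is the vector $(1,k)$. The sum of the three graphs is stationary if slopes change only where two graphs touch and the sum of these two slopes is preserved.

Put $a=x_2-x_1$ and $b=x_3-x_2$. Start with $(a,b)=(0,1)$ and $(\dot a,\dot b)=(1,-5)$. At $t=1/5$ we have $(a,b)=(1/5,0)$. Change the slopes of $x_2$ and $x_3$ by $-8/3$ and $8/3$. Then $(\dot b,\dot a)=(1/3,-5/3)$. This is the mirror image of the initial state, with distances multiplied by $1/5$ and relative slopes by $1/3$. Repeat this step indefinitely. The durations of the steps decrease by the factor $3/5$, so the three graphs meet at $t=1/2$. Continue them as one line with their common limiting slope.

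The slopes have bounded variation, and integration by parts in $t$ shows that the resulting varifold is stationary. It has density at least one, and its vertices accumulate at a point of the line $t=1/2$.

\end{document}
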